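\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\def\K{K\"ahler }
\def\KE{K\"ahler-Einstein }
\def\Ric{\operatorname{Ric}}
\def\tr{\operatorname{tr}}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\p{\partial}
\def\e{\epsilon}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\B{\mathcal B}
\def\U{\mathcal U}
\def\Sup{\mathcal S}

\begin{document}

\title[]{K\"ahler-Einstein metric on hyperbolic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Kobayashi hyperbolic manifold carries a canonical negative \KE metric whenever it is Zariski open in a compact \K manifold, in a Stein space or in a taut complex space. No curvature or completeness condition is assumed. It follows that hyperbolic Zariski open subsets of compact \K manifolds are quasi-projective and of log general type. It also follows that every irreducible compact hyperbolic complex space is Moishezon, which completes the proof of a conjecture of Kobayashi and Ochiai.
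\end{abstract}

\maketitle

\section{introduction}

In \cite{WY16}, Wu and Yau showed that a projective manifold with a \K metric of negative holomorphic sectional curvature has ample canonical bundle, and hence a negative \KE metric; see \cite{TY} for the compact \K case. Noncompact versions were obtained under a two-sided curvature bound \cite{WY20} and in the presence of a good exhaustion function \cite{HLTT}. Lee \cite{Lee} treated Stein manifolds, and noted that there one may drop completeness from both the assumption and the conclusion. For quasi-projective manifolds, Guenancia \cite{Gue} deduced log general type from a negative upper bound on the curvature. In all these works the curvature is used through the Schwarz lemma. The question behind them, which goes back to Kobayashi and Lang \cite{Kob,Lang}, is whether Kobayashi hyperbolicity is already enough. For compact manifolds this was settled very recently, by OpenAI \cite{OAI} in the \K case and by Qin-Tian \cite{QT} and Li-Sun-Wang-Zhou \cite{LSWZ} in general.

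In this paper we answer the question for open and for singular varieties. Let $Y$ be a reduced irreducible complex space of dimension $n\geq1$. Let $M\subset Y_{\rm reg}$ be a nonempty Zariski open subset of $Y$, so that $Y\setminus M$ is a closed analytic subset, possibly empty. Let $\Delta$ be the unit disc. We consider two conditions.
\begin{enumerate}
\item[(A)] Every sequence of holomorphic maps $\Delta\to M$ which converges in $M$ on an annulus $\{r<|z|<1\}$ has a subsequence which converges in $Y$ on $\Delta$. Convergence is locally uniform.
\item[(B)] $Y$ is a compact \K manifold.
\end{enumerate}
Condition (A) holds if $Y$ is Stein or taut, and also if $Y$ is compact and $M$ is hyperbolically embedded in $Y$ \cite[\S5.1]{Kob}.

\begin{thm}\label{main}
Suppose $M$ is Kobayashi hyperbolic and {\rm (A)} or {\rm (B)} holds. Then $M$ admits a smooth \K metric $\omega$ with $\Ric(\omega)=-\omega$ such that $\omega^n\geq(\omega')^n$ for every \K metric $\omega'$ on $M$ with $\Ric(\omega')\leq-\omega'$. If $Y$ is taut, then near each point of $Y$ the metric $\omega$ is bounded from below by a Hermitian metric of $Y$.
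\end{thm}

The maximality determines $\omega$, so $\omega$ depends only on the complex manifold $M$. Earlier constructions on quasi-projective manifolds, such as \cite{TiY,BG}, assume positivity of the log canonical bundle. Here the positivity is a conclusion, and it forces $M$ to be algebraic.

\begin{cor}\label{cor1}
Suppose $Y$ is compact and $M$ is Kobayashi hyperbolic. Assume that $Y$ is a \K manifold, or that $M$ is hyperbolically embedded in $Y$. Then $Y$ is Moishezon, and $M$ is quasi-projective and of log general type. More precisely, if $X\to Y$ is a resolution which is biholomorphic over $M$ and $D=X\setminus M$ has simple normal crossings, then $K_X+D$ is big and one of its multiples defines an injective immersion of $M$ into a projective space.
\end{cor}

This is a logarithmic form of Kobayashi's ampleness conjecture. It extends the log general type theorem of \cite{Gue} from negatively curved to hyperbolic manifolds. Kobayashi and Ochiai \cite{KO} conjectured in 1975 that every irreducible compact hyperbolic complex space is of general type. Qin and Tian \cite{QT} proved this for spaces in Fujiki's class $\mathcal C$. Corollary \ref{cor1} shows that there are no other spaces.

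\begin{cor}\label{cor2}
Every reduced irreducible compact hyperbolic complex space of positive dimension is Moishezon and of general type.
\end{cor}

\begin{ex}
Let $M$ be Stein or quasi-projective, with a Hermitian metric whose holomorphic sectional curvature is at most $-\kappa<0$. The metric need not be \K or complete. Then $M$ is hyperbolic, and Theorem \ref{main} applies.
\end{ex}

\begin{ex}
Let $\Sigma$ be an irreducible closed analytic subset of a ball or a polydisc, with arbitrary singularities. Then $\Sigma_{\rm reg}$ has a negative \KE metric which dominates a multiple of the Euclidean metric near each singular point.
\end{ex}

\begin{ex}
Some condition at infinity is necessary. By Brody's lemma, a thin neighbourhood of a smooth quartic $C\subset\mathbb P^2$ is hyperbolic. It has no metric of negative Ricci curvature, because $K\cdot C=-12$.
\end{ex}

We construct $\omega$ by Perron's method and estimate it by varying extremal holomorphic discs. The idea of varying such a disc along a frame which is unitary on the boundary is taken from \cite{OAI}; see also \cite{Iwai}. The Green energy in Lemma \ref{barrier} is taken from \cite{LSWZ}. Proposition \ref{volume} is a version of the volume estimates in \cite{OAI,QT,Zhang}. There are two new points. The first is a maximum principle for discs which needs no energy penalty, and so applies to noncompact manifolds with no \K metric. The second is a Schwarz lemma for the weak solution of the \KE equation, which gives its regularity without birational geometry.

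\section{tubes around holomorphic discs}

From now on $M$ satisfies the assumptions of Theorem \ref{main}. Write $\Delta_r=\{|z|<r\}$ and $\T=\p\Delta$. Integrals over circles are mean values, and $\nu$ is the normalized area measure on $\Delta$. A \emph{disc} is a holomorphic map $g:\Delta\to M$. It is \emph{closed} if it extends holomorphically past $\overline\Delta$. A \emph{lift} of $g$ is a nowhere vanishing holomorphic section $\ell$ of $g^*\Lambda^nT^{1,0}M$.

By hyperbolicity, every neighbourhood $U$ of a point contains a smaller neighbourhood $U'$ such that, for some $r>0$, $g(0)\in U'$ implies $g(\Delta_r)\subset U$ for all discs $g$. Hence $g'(0)$ is bounded when $g(0)$ stays in a compact set. Also, by Vitali's theorem and connectedness, holomorphic maps from a plane domain to $M$ which tend to a constant on an open subset do so locally uniformly on the whole domain.

We need holomorphic charts which depend analytically on their centre; compare \cite{Dem94}. Take a real analytic Hermitian metric on $M$ \cite{Gra}. Its Chern connection has Christoffel symbols $\Gamma(y,\bar y)$, and freezing $\bar y=\bar y_0$ gives a holomorphic connection near $y_0$. Let $e_{y_0}$ be the exponential map of this connection at $y_0$. Then $e_y(\xi)$ is holomorphic in $\xi$ and real analytic in $(y,\xi)$.

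Fix a smooth Hermitian metric $h_1$, with norm $|\cdot|$ and closed balls $B_r\subset T^{1,0}_yM$. We take $h_1$ so large that each $e_y$ embeds a neighbourhood of $B_3$, and $e_y(B_3)$ has diameter at most $1$ for a fixed complete Riemannian metric.

\begin{lma}\label{model}
Let $\Pi=\{|\operatorname{Re}\tau|<1,\ 0<\operatorname{Im}\tau<3\}$. There is a smooth function $\e:M\to(0,\frac12)$ with the following property. Let $\gamma:\Pi\to M$ be holomorphic, with $\gamma=e_y\circ\xi$ and $|\xi|\leq2$ on $\{\operatorname{Im}\tau<1\}$. If the boundary values of $\xi$ on $(-1,1)$ satisfy $|\xi|\leq2\e(y)$ a.e., then $\gamma(\sqrt{-1}\tau)\in e_y(B_{1/4})$ for $0<\tau\leq2$.
\end{lma}

\begin{proof}
It suffices to find a constant $\e$ for $y$ in a compact set. Otherwise there are counterexamples $\gamma_j$ with $y_j\to y$ and $\e_j\to0$. By the two constants theorem, $\gamma_j\to y$ uniformly on $\{|\operatorname{Re}\tau|\leq\frac12,\ 0<\operatorname{Im}\tau\leq\frac12\}$. Hence $\gamma_j\to y$ locally uniformly on $\Pi$, a contradiction.
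\end{proof}

Let $f$ be a closed disc. Trivialize $f^*T^{1,0}M$ near $\overline\Delta$, and measure $w\in\C^n$ over $z$ with $h_1(f(z))$. The real analytic map $(\zeta,w)\mapsto e_{f(\zeta)}(w)$, where $\zeta\in\T$ and $|w|\leq3$, extends to a holomorphic map $\Phi(z,w)$ for $z$ near $\T$. We have $\Phi(z,0)=f(z)$, and $\Phi(z,\cdot)$ embeds $B_2$. Let $\B=\B(f)$ be the set of discs $g$ such that
\begin{enumerate}
\item[(i)] $g(z)=\Phi(z,w(z))$ on some annulus $\{r<|z|<1\}$, where $w$ is holomorphic and $|w|\leq1$;
\item[(ii)] $\alpha(\zeta):=|w(\zeta)|^2/\e(f(\zeta))^2\leq1$ for a.e.\ $\zeta\in\T$;
\item[(iii)] for $r$ near $1$, the sphere formed by $g|_{\Delta_r}$, $f|_{\Delta_r}$ and the cylinder $\Phi(z,\tau w(z))$, $|z|=r$, $0\leq\tau\leq1$, is homologous to zero in $M$.
\end{enumerate}

\begin{lma}\label{collar}
There is $r_0<1$, depending only on $f$, such that every $g\in\B$ satisfies {\rm (i)} on $A=\{r_0<|z|<1\}$ with $|w|\leq\frac12$.
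\end{lma}

\begin{proof}
Choose $\lambda_0>0$ so small that the following holds for $\lambda\leq\lambda_0$, $\zeta\in\T$, $y=f(\zeta)$ and $z=\zeta e^{\sqrt{-1}\lambda\tau}$ with $\tau\in\overline\Pi$. We have $e_y(B_{1/4})\subset\Phi(z,B_{1/2})$ and $\Phi(z,B_1)\subset e_y(B_2)$, and $\Phi(z,B_{\e(f(z))})\subset e_y(B_{2\e(y)})$ when $|z|=1$.

Suppose (i) holds with $r=e^{-\lambda}$, $\lambda\leq\lambda_0$. Apply Lemma \ref{model} to $\gamma(\tau)=g(\zeta e^{\sqrt{-1}\lambda\tau})$ for each $\zeta$. Then (i) holds with $r=e^{-2\lambda}$ and $|w|\leq\frac12$. Repeating this gives the lemma with $r_0=e^{-\lambda_0}$.
\end{proof}

A disc $g\in\B$ is determined by $w$, and also by $w|_\T$. Fix $r_1\in(r_0,1)$ and an annulus $A'\Subset A$ containing $\{|z|=r_1\}$. Let $\|w\|$ be the norm of $L^2(A')$. By Montel's and Vitali's theorems the functions $w$ form a precompact set for this norm, and on this set convergence in norm is locally uniform convergence on $A$.

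The discs of $\B$ may still leave every compact subset of $M$ over $\overline\Delta_{r_0}$. The next lemma deals with this. It is the only step in the construction of $\omega$ which uses (A) or (B).

\begin{lma}\label{barrier}
Let $w_*$ be a limit of functions $w$ coming from $\B$. For small $\kappa>0$ there is a function $\Gamma:\U\to(-\infty,0]$ on $\U=\{g\in\B:\|w-w_*\|\leq\kappa\}$ with the following properties.
\begin{enumerate}
\item Every sequence in $\U$ on which $\Gamma$ is bounded has a subsequence converging locally uniformly on $\Delta$ to an element of $\U$. The function $\Gamma$ is continuous for this convergence.
\item For some constant $C$, the function $\Gamma+C\|w\|^2$ is smooth and plurisubharmonic along holomorphic families in $\U$.
\item For each $x\in M$, the quantity $\log|\ell(0)|^2-\int_{|z|=r_1}\log|\ell|^2$ is bounded above on the lifts of those $g\in\U$ with $g(0)=x$.
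\end{enumerate}
\end{lma}

\begin{proof}
Let $X\to Y$ be a resolution which is biholomorphic over $M$, such that $D=X\setminus M$ is a divisor. Over each relatively compact subset of $Y$ we may take it to be a finite composition of blow-ups with centres over $Y\setminus M$ \cite{BM}.

We claim that for small $\kappa$ there are a \K form $\eta$ on an open subset of $\Delta\times X$, and a compact subset $Q$ of this open set, such that the graphs of all $g\in\U$ over $\overline\Delta_{r_1}$ lie in $Q$ and have bounded $\eta$-area. Note that on $|z|=r_1$ these discs stay in a compact subset of $M$ and have bounded derivative.

In case (B), $X$ is compact K\"ahler, and the area bound follows from (iii) and Stokes' theorem. In case (A), discs with $w\to w_*$ subconverge to a map $g_*:\Delta\to Y$, which is unique by the identity theorem. So for small $\kappa$ all $g\in\U$ are uniformly close to $g_*$ on $\overline\Delta_{r_1}$. The graph of $g_*$ has a Stein neighbourhood in $\Delta\times Y$ \cite{Siu}; let $\psi$ be smooth and strictly plurisubharmonic there. Over a relatively compact part of this neighbourhood there is a divisor $E$ supported in $D$, with defining section $s_E$, such that $-E$ is relatively ample. For a suitable metric on $E$ and large $C$, the form $\eta=\ddb(C\psi+\log|s_E|^2)$ extends across $D$ as a \K form. The discs miss $D$, so Stokes' theorem again bounds the area. This proves the claim.

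Write $g^*\eta$ for the pull-back of $\eta$ by the graph. Let $\phi\leq0$ solve $\ddb\phi=g^*\eta$ on $\Delta_{r_1}$ with zero boundary values. With area integrals over $\Delta_{r_1}$, put
$$\Gamma(g)=\int\phi\,\phi_{z\bar z}.$$
Up to a positive factor, this is the double integral of the (negative) Green function against $g^*\eta\otimes g^*\eta$.

(1) Suppose the derivatives of a sequence are unbounded on $\overline\Delta_{r_1}$. Brody's rescaling in $Q$ produces a nonconstant entire curve. So a fixed amount of area concentrates in shrinking discs near a point of $\overline\Delta_{r_0}$, and $\Gamma\to-\infty$ along a subsequence. Hence a sequence with bounded $\Gamma$ subconverges to a map $\Delta\to X$. This map sends $A$ into $M$, so it misses $D$ by Hurwitz's theorem. Conditions (i)--(iii) pass to the limit, and continuity of $\Gamma$ is clear.

(2) For a family with parameter $s\in\C$, write the pull-back of $\eta$ as $\ddb\Theta(z,s)$. Then $\Theta-\phi$ is harmonic in $z$. The maximum principle gives $\phi_{s\bar s}\geq\Theta_{s\bar s}-\max_{|z|=r_1}\Theta_{s\bar s}$. Integration by parts shows that $\phi_{s\bar z}$ is orthogonal to $(\Theta-\phi)_{s\bar z}$, so $\int|\phi_{s\bar z}|^2\leq\int|\Theta_{s\bar z}|^2$. Since $\Theta$ is plurisubharmonic,
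$$\Gamma_{s\bar s}=2\int\left(\phi_{s\bar s}\phi_{z\bar z}-|\phi_{s\bar z}|^2\right)\geq-2\max_{|z|=r_1}\Theta_{s\bar s}\int\Theta_{z\bar z}\geq-C\|\p_sw\|^2.$$

(3) The curvature of a smooth metric on $\Lambda^nT^{1,0}X$ is bounded by $C\eta$ on $Q$. By Jensen's formula, the quantity in question is at most $C+C\int\log(r_1/|z|)\,g^*\eta$. This is bounded, because the area is bounded and the discs have bounded derivative near $z=0$.
\end{proof}

\begin{lma}\label{spray}
For each $g\in\B$ there are a ball $B\subset\C^n$ and a holomorphic map $F:\Delta\times B\to M$ such that $F(z,0)=g(z)$, each $F(z,\cdot)$ is an embedding, and
$$F(z,t)=\Phi(z,w(z)+\beta(z,t))\qquad\text{for }r_1<|z|<1.$$
Here $\beta$ is holomorphic near $\{r_1\leq|z|\leq1\}\times\overline B$, and $\p_t\beta$ is invertible.
\end{lma}

\begin{proof}
Take $r_0<r'<r''<r_1$ and a small open ball $B'$. Let $Z_1\subset\Delta_{r_1}\times M$ be the union of $\Delta_{r''}\times M$ and the tube $\{(z,\Phi(z,w(z)+\xi)):r'<|z|<r_1,\ \xi\in B'\}$. Glue $\{r''<|z|<2\}\times B'$ to $Z_1$ over $r''<|z|<r_1$, using the coordinate $\xi$. Since whole fibres are identified, the result is a Hausdorff manifold with a submersion onto $\Delta_2$. The graph of $g$ and $\{\xi=0\}$ form a section.

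A neighbourhood of a section over a Stein base is fibrewise biholomorphic to a neighbourhood of the zero section of its normal bundle \cite[\S3.3]{For}. This bundle is trivial over $\Delta_2$. Restricting to $\overline\Delta$ gives $F$.
\end{proof}

\section{approximation using supersolutions}

A \emph{weight} is a function $v$ on the nonzero elements of $\Lambda^nT^{1,0}M$ with $v(\lambda\ell)=v(\ell)+\log|\lambda|^2$. In coordinates we identify it with $v(\p_1\wedge\dots\wedge\p_n)$. The difference of two weights is a function on $M$, the form $\ddb v$ is well defined, and $\log\det h$ is a weight for each Hermitian metric $h$. A smooth strictly plurisubharmonic weight $u$ with
\begin{equation}\label{KE}
\det(u_{i\bar j})=e^u
\end{equation}
gives the \KE metric $\omega=\ddb u$. A smooth strictly plurisubharmonic weight $\psi$ with $\det(\psi_{i\bar j})\geq e^\psi$ is called a \emph{subsolution}.

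A \emph{smooth supersolution} is a smooth weight $v$ on an open set, together with a Hermitian metric $h$ there, such that
\begin{equation}\label{super}
\tr_h\ddb v\leq n,\qquad\log\det h\leq v.
\end{equation}
Smooth solutions of \eqref{KE} are examples, with $h=\ddb u$. A \emph{supersolution} is a weight which is locally the minimum of finitely many smooth supersolutions.

\begin{lma}\label{compare}
If $\psi$ is a subsolution and $v$ is a supersolution, then $\psi-v$ has no positive local maximum.
\end{lma}

\begin{proof}
At a local maximum we may replace $v$ by a smooth branch $(v,h)$ which attains the minimum. Then $n\geq\tr_h\ddb\psi\geq ne^{(\psi-v)/n}$ by the arithmetic-geometric mean inequality.
\end{proof}

Fix a Hermitian metric $h_0$ such that
\begin{equation}\label{h0}
e_y^*h_0\geq\e(y)^{-2}h_1(y)\quad\text{on }B_1,\text{ for all }y\in M.
\end{equation}
This is possible because the sets $e_y(B_1)$ leave every compact set as $y$ does. Let $\varrho\geq0$ be a smooth exhaustion function. On $\{\varrho<k\}$, $k=1,2,\dots$, put
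$$h^k=A_k(k-\varrho)^{-2}h_0,\qquad v^k=\log\det h^k.$$
For large $A_k$, the pair $(v^k,h^k)$ satisfies \eqref{super} and $h^k\geq kh_0$. Set $v^k=+\infty$ outside $\{\varrho<k\}$. The minimum $v^0=\min_kv^k$ is locally finite, so it is a supersolution on $M$. Let $\Sup$ be the set of supersolutions on $M$ which agree with $v^0$ outside a compact set, and define
$$u=\inf_{v\in\Sup}v.$$

\begin{lma}\label{perron}
The weight $u$ is the limit of a decreasing sequence in $\Sup$. On each relatively compact coordinate ball, it is the limit of a decreasing sequence of smooth solutions of \eqref{KE}. Moreover $\psi\leq u$ for every subsolution $\psi$ on $M$.
\end{lma}

\begin{proof}
The elements of $\Sup$ are continuous and $\Sup$ is closed under minima. So Lindel\"of's theorem gives $v_j\in\Sup$ with $v_j\downarrow u$.

On the boundary of the ball choose smooth data strictly between $v_j+2^{-j-1}$ and $v_j+2^{-j}$. By \cite{CKNS} there is a smooth solution $u_j$ of \eqref{KE} with these boundary values. Lemma \ref{compare} shows that $u_j$ decreases and that $u_j\leq v_j+2^{-j}$. The weight equal to $\min(u_j,v_j)$ in the ball and to $v_j$ outside belongs to $\Sup$. Hence $u\leq u_j$, and so $u_j\downarrow u$.

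Finally, Lemma \ref{compare} gives $\psi\leq v^k$ for all $k$, and then $\psi\leq v$ for all $v\in\Sup$.
\end{proof}

We do not yet know that $u>-\infty$. To prove this we integrate weights over the boundaries of discs.

Let $g\in\B(f)$. On $A$ we have the frame $\ell_\Phi(z)=\det\p_w\Phi(z,w(z))$ of $g^*\Lambda^nT^{1,0}M$. By (iii), every lift of $g$ has the form $\ell=e^\lambda\ell_\Phi$ on $A$ with $\lambda$ single valued. For a continuous weight $v$ the limit
$$m_v(\ell)=\lim_{r\to1}\int_{|z|=r}v(\ell)$$
therefore exists. Exactly one lift has only negative powers of $z$ in the Laurent series of $\lambda$; we call it \emph{normalized}. It depends continuously on $g$ for locally uniform convergence, and it satisfies
\begin{equation}\label{mv}
m_v(\ell)=\int_\T v(\ell_\Phi).
\end{equation}
The right side is bounded on $\B$, and it is continuous in $w\in L^2(\T)$.

\section{a-priori estimates for the supersolutions}

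Fix $v\in\Sup$. A functional $J(\ell)\in[-\infty,\infty)$ of lifted discs is called \emph{admissible} if $\Psi=J-m_v$ depends only on the disc, and the following holds on each $\B(f)$:
\begin{itemize}
\item $\Psi$ is bounded above;
\item $\limsup\Psi(g_j)\leq\Psi(g)$ if $g_j\to g$ locally uniformly and $w_j\to w$ in $L^2(\T)$;
\item $\Psi(g(r\,\cdot))\to\Psi(g)$ as $r\to1$.
\end{itemize}
By the last condition, $\Psi$ has the same supremum over the closed discs as over the union of the sets $\B(f)$.

The following is our maximum principle. The ball $B$ is centred at $0\in\C^n$.

\begin{prop}\label{maxp}
There is a constant $C_v$ with the following property. Let $J$ be admissible, $f$ a closed disc with $\Psi(f)>-\infty$, and $\varepsilon>0$. Then there are $g\in\B(f)$, $b\geq0$, a Hermitian matrix $P$, and a holomorphic map $G:\Delta\times B\to M$ with $G(z,0)=g(z)$ and each $G(z,\cdot)$ an embedding, as follows. Put $\ell(z,s)=\det\p_sG(z,s)$. Let $\ell_{s,s'}(z)=\ell(z,s+zs')$, which is a lift of $g_{s,s'}(z)=G(z,s+zs')$.
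\begin{enumerate}
\item[(a)] $\Psi(g)\geq\Psi(f)+b-\varepsilon$.
\item[(b)] $m_v(\ell_{0,0})\geq-C_v\sqrt b$ and $\tr P\leq n+C_v\sqrt b$.
\item[(c)] Near $(s,s')=0$ we have $J(\ell_{s,s'})\leq q(s,s')$, with equality at $0$. Here $q$ is a $C^2$ function whose complex Hessians at $0$ satisfy $q_{s\bar s}\leq P$ and $q_{s'\bar s'}\leq P$.
\item[(d)] $\ell(z,s)$ is the product of a bounded outer function of $z$ and a map with relatively compact image in $\Lambda^nT^{1,0}M\setminus\{0\}$. This map is continuous in $s$, uniformly in $z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the disc.} Put $\chi(\alpha)=\alpha^2/(1-\alpha)$ and $b(g)=\int_\T\chi(\alpha)\in[0,\infty]$, with $\alpha$ as in (ii). Then $b(f)=0$, and $b$ is lower semicontinuous in $w\in L^2(\T)$ by Fatou's lemma. Choose $\delta>0$ with $4\delta\|w\|^2\leq\varepsilon$ on $\B$, and let
$$S=\sup_\B\left(\Psi-b+2\delta\|w\|^2\right)\in[\Psi(f),\infty).$$
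Take a maximizing sequence with $w\to w_*$, and let $\kappa,\U,\Gamma$ be given by Lemma \ref{barrier}. On $\U$ consider
$$\Psi'=\Psi-b+N,\qquad N=2\delta\|w\|^2-\delta\|w-w_*\|^2+\delta'\Gamma.$$
For small $\delta'>0$, the function $N$ is plurisubharmonic along holomorphic families, by Lemma \ref{barrier}(2). Also $\sup\Psi'\to S$ as $\delta'\to0$, whereas $\Psi'\leq S-\delta\kappa^2/4$ where $\|w-w_*\|\geq\kappa/2$.

Regard $\Psi'$ as a function of $w\in L^2(\T)$, equal to $-\infty$ outside $\U$. It is upper semicontinuous by Lemma \ref{barrier}(1). Stegall's principle \cite{Ste} states that an upper semicontinuous function, bounded above on a closed ball of a Hilbert space, attains its maximum after adding a suitable continuous linear functional of arbitrarily small norm. So $\Psi'+\operatorname{Re}L$ attains its maximum at some $g\in\U$, with $L$ complex linear and as small as we like. For small $\delta'$ and $L$ we have $\|w-w_*\|<\kappa/2$, and (a) holds with $b=b(g)<\infty$.

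\emph{Step 2: the frame.} Fix, once for $v$, a locally finite family of smooth branches representing it. Outside a compact set use the branches $(v^k,h^k)$. For a.e.\ $\zeta\in\T$ choose measurably a branch $(v_\zeta,h_\zeta)$ which equals $v$ at $g(\zeta)$, and is at least $v$ on a neighbourhood of uniform size. Then $h_\zeta\geq c_vh_0$ at $g(\zeta)$, where $c_v>0$ depends only on $v$.

Let $F$ be given by Lemma \ref{spray}. The matrix of $h_\zeta$ in the frame $\p_tF(\zeta,0)$ is measurable and bounded, with bounded inverse. By the Wiener-Masani factorization \cite{WM}, there is a bounded holomorphic matrix $V$ on $\Delta$, with bounded inverse, such that the frame $\p_tF(\zeta,0)V(\zeta)$ is $h_\zeta$-unitary a.e. Since $\log\frac1{1-\alpha}\leq\sqrt{\chi(\alpha)}$, there is an outer function $k$ with $|k|^2=(1-\alpha)^3$ on $\T$. Put
$$G(z,s)=F(z,k(z)V(z)s).$$
Then (d) holds. By \eqref{super},
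$$m_v(\ell_{0,0})\geq3n\int_\T\log(1-\alpha)\geq-3n\sqrt b.$$

\emph{Step 3: the variation.} On $\T$, the function $w$ of $g_{s,s'}$ differs from that of $g$ by $O(|(s,s')|)(1-\alpha)^{3/2}$. So for small $(s,s')$ the new value of $1-\alpha$ is at least half the old one, and $g_{s,s'}\in\U$.

The second derivatives of $\chi(\alpha)$ in $(s,s')$ are bounded uniformly in $\zeta$, because $\chi''=2(1-\alpha)^{-3}$. Thus $b(g_{s,s'})$ is $C^2$. We have $\chi'+\alpha\chi''\leq4\alpha(1-\alpha)^{-3}$. By \eqref{h0} and $h_\zeta\geq c_vh_0$, the trace of the complex Hessian of $b(g_{s,s'})$ in $s$ at $0$ is therefore at most $C_v\int_\T\alpha\leq C_v\sqrt b$.

Replacing $v$ by $v_\zeta$ in the boundary integral gives a $C^2$ function $m(s,s')\geq m_v(\ell_{s,s'})$, with equality at $0$. The trace of its complex Hessian in $s$ at $0$ is
$$\int_\T|k|^2\tr_{h_\zeta}\ddb v_\zeta\leq n.$$
Let $P$ be the complex Hessian of $m+b$ in $s$ at $0$. It is also the complex Hessian in $s'$, since $|\zeta|=1$. This proves (b). By the maximality of $g$, (c) holds with $q=m+b-N-\operatorname{Re}L+\text{const}$.
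\end{proof}

We first bound the volume form from below.

\begin{prop}\label{volume}
The weight $u$ is locally bounded.
\end{prop}

\begin{proof}
We only need a lower bound. Fix $x$ in a compact subset of a coordinate chart, and use the Euclidean norms of the chart at $x$. There is $a>0$, independent of $x$, with $|g'(0)|\leq a$ for all discs with $g(0)=x$. For $v\in\Sup$ put
$$J(\ell)=a^{-2}|g'(0)|^2+\log|\ell(0)|^2\quad\text{if }g(0)=x,$$
and $J=-\infty$ otherwise. This is admissible. The upper bound on $\B(f)$ follows from \eqref{mv} and Lemma \ref{barrier}(3), since finitely many sets $\U$ cover $\B(f)$.

Apply Proposition \ref{maxp}, and let $W=\p_sG(0,0)$. Then
$$J(\ell_{0,s'})=a^{-2}|g'(0)+Ws'|^2+\log|\det W|^2.$$
By (b) and (c), $\tr W^*W\leq a^2(n+C_v\sqrt b)$. Hence $\log|\det W|^2\leq n\log a^2+C_v\sqrt b$, and
$$\Psi(f)+b-\varepsilon\leq\Psi(g)\leq1+n\log a^2+2C_v\sqrt b.$$
It follows that $\Psi$ is bounded above on all closed discs. Now choose $f$ with $\Psi(f)\geq\sup\Psi-\varepsilon$. Then $b\leq2\varepsilon$ by (a), and letting $\varepsilon\to0$ gives $\sup\Psi\leq1+n\log a^2$. For the constant disc, $\Psi=-v(x)$. So $v(x)\geq-1-n\log a^2$ for all $v\in\Sup$.
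\end{proof}

By Lemma \ref{perron}, $u$ is now plurisubharmonic. In any coordinates, and for every constant positive matrix $Q$, it satisfies $\tr(Q\cdot(u_{i\bar j}))\geq n(e^u\det Q)^{1/n}$ as distributions. By Jensen's inequality the same holds for each mollification $u^\sigma$. Optimizing in $Q$ gives
\begin{equation}\label{moll}
\det(u^\sigma_{i\bar j})\geq e^{u^\sigma}.
\end{equation}
The next proposition is our Schwarz lemma.

\begin{prop}\label{schwarz}
There is an integer $p=p(n)\geq2$ with the following property. Let $y$ be a holomorphic map from an open subset of $M$ to $\C^N$, such that $\{|y|\leq1\}$ is closed in $M$. Suppose $|(y\circ g)'(0)|\leq a$ for all discs $g$ centred in this set. Then on $\{|y|<1\}$,
$$\ddb u\geq2(1+a)^{-2p}(1-|y|^2)^{2p}\,\ddb|y|^2.$$
\end{prop}

\begin{proof}
For a disc $g$ centred in $\{|y|<1\}$, put $\rho=1-|y(g(0))|^2$, $\xi=(y\circ g)'(0)$, $\mu=|\xi|^2/\rho^2$, and
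$$R(g)=(1+a)^{-2p}\rho^{2p+2}\gamma(\mu),\qquad\gamma(\mu)=\mu(1+\sqrt\mu)^{2p-2}.$$
Put $R=0$ for all other discs. Then $R$ is continuous and $R\leq\min(1,\mu)$. We claim that every closed disc $f$, with a lift $\ell$ defined near $\overline\Delta$, satisfies
\begin{equation}\label{claim}
R(f)\leq\int_\T u(\ell)-\int_\Delta u(\ell)\,d\nu.
\end{equation}
This implies the proposition. Indeed, apply it in local coordinates to $f(z)=x+rze$ and divide by $r^2$. As $r\to0$, the right side tends to $\frac12u_{e\bar e}$ as a distribution in $x$.

Suppose \eqref{claim} fails. By Lemma \ref{perron} there is $v\in\Sup$ such that
$$\Psi=R-E,\qquad E=m_v(\ell)-\int_\Delta u(\ell)\,d\nu,$$
has positive supremum $\Psi_*$. Since $u(\ell)$ is subharmonic and $u\leq v$, we have $E\geq0$ and $\Psi\leq1$. The functional $J=R+\int u(\ell)\,d\nu$ is admissible. Upper semicontinuity follows from \eqref{mv} and Fatou's lemma, using normalized lifts. The condition on $g(r\,\cdot)$ follows from the monotonicity of circular means.

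Apply Proposition \ref{maxp} with $\Psi(f)\geq\Psi_*-\varepsilon$, so that $b\leq2\varepsilon$. For small $\varepsilon$ we have $\Psi(g)\geq\Psi_*/2\geq C_v\sqrt b$. Evaluate $R,E,\rho,\xi,\mu$ at $g$, and put $\tau=\min(1,\mu)$. Then $\rho>0$, $\xi\neq0$, and
\begin{equation}\label{small}
E<R\leq\tau,\qquad\tr P\leq n+\tau,\qquad m_v(\ell_{0,0})\geq-\tau.
\end{equation}
Below, $C$ denotes constants which depend only on $n$.

\emph{Step 1: three inequalities.} The function $U(z,s)=u(\ell(z,s))$ is plurisubharmonic. By (d), it is the sum of a bounded function and a $\nu$-integrable harmonic function of $z$. Let $U^\sigma\downarrow U$ be its radial mollifications in $s$. Put
$$\Xi^\sigma(s,s')=\int_\Delta U^\sigma(z,s+zs')\,d\nu,$$
and define $\Xi$ in the same way from $U$. Then $\Xi^\sigma$ is smooth, $\Xi^\sigma\downarrow\Xi$, and $\Xi(0)=m_v(\ell_{0,0})-E\geq-2\tau$.

Regard $R(g_{s,s'})$ as a smooth function of $(s,s')$. By (c), the function $R+\Xi-q-|(s,s')|^4$ has a strict maximum at $0$. Hence $R+\Xi^\sigma-q-|(s,s')|^4$ has local maxima $(s_\sigma,s'_\sigma)\to0$, and $\Xi^\sigma(s_\sigma,s'_\sigma)\to\Xi(0)$. Put $H(z)=U^\sigma_{s\bar s}(z,s_\sigma+zs'_\sigma)$. For small $\sigma$, the second derivative test and \eqref{moll} give
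\begin{align}
R_{s\bar s}+\int H\,d\nu&\leq P+\tau I,\label{one}\\
R_{s'\bar s'}+\int|z|^2H\,d\nu&\leq P+\tau I,\label{two}\\
\int\log\det H\,d\nu&\geq-3\tau,\label{three}
\end{align}
where the derivatives of $R$ are taken at $0$.

Let $W=\p_s(y\circ G)(0,0)$. Since $\gamma$ is convex and $\gamma(0)=0$,
$$R_{s'\bar s'}=W^*R_{\xi\bar\xi}W\geq R|\xi|^{-2}W^*W.$$
So the trace of \eqref{two} gives
\begin{equation}\label{crude}
R|\xi|^{-2}W^*W\leq R_{s'\bar s'}\leq CI,\qquad\int|z|^2\tr H\,d\nu\leq C.
\end{equation}
Next, $\log\gamma(\mu)$ is a convex increasing function of $\log\mu$, and $\log\mu$ is plurisubharmonic in $(s,s')$. Hence $\log R-(2p+2)\log\rho$ is plurisubharmonic. Also $\ddb\log\rho\geq-\rho^{-2}\ddb|y|^2$. Therefore
\begin{equation}\label{Rss}
R_{s\bar s}\geq-(2p+2)R\rho^{-2}W^*W\geq-Cp\mu I.
\end{equation}

\emph{Step 2: comparing the frame with $g'$.} Let $c(z,s)=(\p_sG)^{-1}\p_zG$ and $c(z)=c(z,0)$. Then $c$ is holomorphic and $Wc(0)=\xi$. Let $\lambda_{\min}$ be the least eigenvalue of $H$, and put
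$$\Lambda=\limsup_{\sigma\to0}\int\log^+\frac1{\lambda_{\min}}\,d\nu.$$
We claim that
\begin{equation}\label{c0}
|c(0)|^2\leq2Ee^{2\Lambda}.
\end{equation}
The function $\phi(z)=U^\sigma(z,s_\sigma+zs'_\sigma)$ is subharmonic. By the Riesz formula, (d) and $u\leq v$,
$$\int(1-|z|^2)\phi_{z\bar z}\,d\nu=\lim_{r\to1}\int_{|z|=r}\phi-\int\phi\,d\nu\leq E+o(1)$$
as $\sigma\to0$.

The current $\ddb U$ is the pull-back of $\ddb u$ by $G$. Its value on the vector $(1,s'_\sigma)$ is thus the value of $U_{s\bar s}$ on $c(z,s)+s'_\sigma$. On the support of the mollifier, this vector tends to $c(z)$ locally uniformly in $z$. So for fixed $r<1$ and $\theta\in(0,1)$, the Cauchy-Schwarz inequality gives
$$\phi_{z\bar z}\geq(1-\theta)H(c,\bar c)-o(1)\tr H\quad\text{on }\Delta_r.$$
By \eqref{one}, $\int\tr H\,d\nu$ is bounded independently of $\sigma$. Hence
$$\limsup_{\sigma\to0}\int_{\Delta_r}(1-|z|^2)H(c,\bar c)\,d\nu\leq E.$$
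Let $m_r$ be the mass of $(1-|z|^2)\,d\nu$ on $\Delta_r$, so that $m_r\to\frac12$ as $r\to1$. The function $\log|c|^2$ is subharmonic, and $|c|^2\leq H(c,\bar c)/\lambda_{\min}$. Averaging against this measure and using Jensen's inequality gives $|c(0)|^2\leq(E/m_r)e^{\Lambda/m_r}$. Letting $r\to1$ proves \eqref{c0}.

\emph{Step 3: the contradiction.} We have
$$\log^+\frac1{\lambda_{\min}}\leq n\log^+\tr H-\log\det H,\qquad\log^+\tr H\leq|z|^2\tr H-\log|z|^2.$$
So $\Lambda\leq C$ by \eqref{three} and \eqref{crude}. Together with \eqref{small}, \eqref{crude} and \eqref{c0}, this gives
\begin{equation}\label{rough}
R_{\xi\bar\xi}(\xi,\bar\xi)=R_{s'\bar s'}(c(0),\overline{c(0)})\leq CR.
\end{equation}

Suppose now that $p\mu\leq1$, so that $\tau=\mu$. Then \eqref{small}, \eqref{one}, \eqref{three} and \eqref{Rss} give
$$\int(\tr H-n-\log\det H)\,d\nu\leq Cp\tau.$$
For $\lambda>0$ and $d=\lambda-1-\log\lambda$ we have $|\lambda-1|+|\log\lambda|\leq C(\sqrt d+d)$. Applying this to the eigenvalues of $H$ gives
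$$\int|H-I|\,d\nu+\Lambda\leq C\sqrt{p\tau}.$$
Now \eqref{one} and \eqref{Rss} give $P\geq(1-C\sqrt{p\tau})I$. Since $\tr P\leq n+\tau$, it follows that $P\leq(1+C\sqrt{p\tau})I$. As $\int|z|^2d\nu=\frac12$, inequality \eqref{two} becomes $R_{s'\bar s'}\leq(\frac12+C\sqrt{p\tau})I$. By \eqref{c0} and $E<R$,
\begin{equation}\label{sharp}
R_{\xi\bar\xi}(\xi,\bar\xi)\leq(1+C\sqrt{p\tau})R.
\end{equation}
If $p\mu>1$, then $p\tau\geq1$ and \eqref{sharp} follows from \eqref{rough}. So \eqref{sharp} always holds.

On the other hand,
$$\frac{R_{\xi\bar\xi}(\xi,\bar\xi)}R=\frac{(\mu\p_\mu)^2\gamma}\gamma\geq\left(1+\frac{(p-1)\sqrt\mu}{1+\sqrt\mu}\right)^2\geq1+(p-1)\sqrt\tau.$$
Since $\tau>0$, we obtain $p-1\leq C\sqrt p$. This is false if $p=p(n)$ is large, which proves \eqref{claim}.
\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{volume} and Lemma \ref{perron}, $u$ is locally a bounded decreasing limit of smooth solutions of \eqref{KE}. So it solves \eqref{KE} in the sense of Bedford and Taylor \cite{BT}.

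Apply Proposition \ref{schwarz} to local coordinates. Near each point we get $\ddb u\geq c\,\omega_0$, where $c>0$ and $\omega_0$ is the Euclidean form. Hence
$$c^{n-1}\ddb u\wedge\omega_0^{n-1}\leq(\ddb u)^n=e^u\omega_0^n.$$
Thus the Laplacian of $u$ is locally bounded, and $u\in C^{1,\alpha}$. A weak solution with bounded Laplacian and positive H\"older continuous right side is $C^{2,\alpha}$ \cite{Wang}. By Schauder theory $u$ is smooth, and $\omega=\ddb u$ is a \K metric with $\Ric(\omega)=-\omega$.

If $\Ric(\omega')\leq-\omega'$, then $\log\det\omega'$ is a subsolution. So $(\omega')^n\leq\omega^n$ by Lemma \ref{perron}.

Finally suppose $Y$ is taut. Let $y$ be a local embedding of $Y$ into $\C^N$ which vanishes at a given point, scaled so that $\{|y|\leq1\}$ is compact. Discs in $Y$ centred in this set form a relatively compact family. So Proposition \ref{schwarz} applies to $y$, and gives the last assertion.
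\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Theorem \ref{main} applies. Near a point of $D$, the manifold $M$ contains a product $(\Delta^*)^k\times\Delta^{n-k}$, where $D=\{z_1\cdots z_k=0\}$. By the Schwarz lemma for volume forms, $\omega^n$ is at most a multiple of the Poincar\'e volume form of this product. Hence
\begin{equation}\label{growth}
u+\sum_{i\leq k}\log|z_i|^2\leq C
\end{equation}
near the point. The left side therefore extends as a plurisubharmonic function. These functions define a singular metric on $K_X+D$ whose curvature current $T\geq0$ has $\int_XT_{\rm ac}^n=\int_M\omega^n>0$, where $T_{\rm ac}$ is the absolutely continuous part. By Popovici \cite{Pop}, a line bundle with such a metric on a compact complex manifold is big. So $K_X+D$ is big, and $X$ and $Y$ are Moishezon.

In particular $M$ contains a Stein Zariski open subset $M'$. Fix two points of $M$. Let $\psi$ be a compactly supported function with $\ddb\psi\geq-C\omega$ and with logarithmic poles of large order at these points. For large $m$, solve the $\bar\partial$ equation on $M'$ for $(m-1)K_M$-valued $(n,1)$-forms, with the weight $(m-1)u+\psi$ \cite{Dem82}. This gives sections $\sigma$ of $mK_M$ with prescribed $1$-jets at the two points and $\int|\sigma|^2e^{-(m-1)u}<\infty$. They extend across $M\setminus M'$ because they are locally $L^2$. By \eqref{growth} they extend to sections of $m(K_X+D)$.

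The pairs of points, and the tangent directions, which are not separated by $m(K_X+D)$ form analytic subsets of the compact manifolds $X\times X$ and $\mathbb P(TX)$. These subsets decrease along the sequence $m=j!$, so they stabilize. Hence one multiple gives an injective immersion of $M$.

This map is meromorphic on $X$. It lifts to an injective holomorphic map from $M$ to the normalization of the closure of its image, which is a normal projective variety of dimension $n$. The lift is an open embedding with constructible image. So $M$ is quasi-projective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $Y$ is compact and hyperbolic, then $M=Y_{\rm reg}$ is hyperbolically embedded in $Y$. By Corollary \ref{cor1}, $Y$ is Moishezon, and so it belongs to Fujiki's class $\mathcal C$. By \cite[Theorem B]{QT}, a reduced irreducible compact hyperbolic space of positive dimension in this class is of general type.
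\end{proof}

\begin{rem}
Theorem \ref{main} does not assert that $\omega$ is complete, and in general it is not. A punctured ball in $\C^n$, $n\geq2$, satisfies the assumptions but has no complete negative \KE metric \cite{MY}. If $M$ does have a complete metric with $\Ric(\omega')=-\omega'$, as in \cite{Lee}, then $\omega'=\omega$. This follows from the maximality of $\omega$ and the Schwarz lemma for volume forms \cite{MY}.
\end{rem}

\begin{rem}
The theorem of \cite{QT} is used only in the last sentence of the proof of Corollary \ref{cor2}. For a compact hyperbolic manifold $M=Y$, Theorem \ref{main} gives a proof of the ampleness of $K_M$ which uses neither the minimal model program nor the Aubin-Yau theorem.
\end{rem}

\end{document}
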